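# Finite-time blow-up without symmetry for the bosonic Landau and Boltzmann equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spatially homogeneous Landau–Bose–Einstein equation with Coulomb potential blows up in finite time for every bounded, rapidly decaying datum below the critical temperature. No symmetry is assumed. The same holds for the Boltzmann–Nordheim equation with cut-off Maxwellian or soft potentials, including spatially inhomogeneous data on the torus. More generally, for both equations on the torus, every function-valued solution below the critical temperature that obeys the conservation laws and the H-theorem has bounded lifespan. These results follow from a new inequality: below the critical temperature, the entropy dissipation is bounded away from zero.

## 1. Introduction

### 1.1 The equations

Write $u=v-v_*$, $\hat u=u/|u|$, $\langle v\rangle=(1+|v|^2)^{1/2}$ and $F=f(1+f)$. Let $d\sigma$ be the uniform probability measure on $S^2$, and put
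$$v'=\tfrac12(v+v_*+|u|\sigma),\qquad v_*'=\tfrac12(v+v_*-|u|\sigma),\qquad \cos\theta=\hat u\cdot\sigma ,$$
$$P=ff_*(1+f')(1+f_*'),\qquad P'=f'f_*'(1+f)(1+f_*).$$
With the quantum parameter normalised to one, the bosonic Landau–Coulomb and Boltzmann–Nordheim operators are
$$Q_L(f)=\operatorname{div}\int K(u)\,(F_*\nabla f-F\nabla f_*)\,dv_*,\qquad K(u)=\frac{I-\hat u\otimes\hat u}{|u|},$$
$$Q_B(f)=\iint W(|u|,\cos\theta)\,(P'-P)\,d\sigma\,dv_* .$$
For $Q=Q_L$ or $Q_B$ we study
$$\partial_tf+v\cdot\nabla_xf=Q(f),\qquad x\in\mathbb T^3,\quad v\in\mathbb R^3, \tag{1}$$
where the torus has volume one. Homogeneous solutions are those independent of $x$.

The mass, energy and entropy of $f\ge0$ are
$$M=\int f,\qquad E=\int|v|^2f,\qquad S=\int\Phi(f),\qquad \Phi(f)=(1+f)\log(1+f)-f\log f .$$
The integrals include $x$ when $f$ depends on it. Set
$$h=\frac f{1+f},\qquad g=-\log h=\Phi'(f)\in(0,\infty],\qquad d\Lambda=dv\,dv_*\,d\sigma .$$
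The entropy dissipations are
$$D_L(f)=\frac12\iint FF_*\,(\nabla g-\nabla g_*)\cdot K(u)(\nabla g-\nabla g_*)\,dv\,dv_*,$$
$$D_B(f)=\frac14\int W\,\Gamma\,d\Lambda,\qquad \Gamma=(P-P')\log(P/P')\in[0,\infty].$$
Here $\nabla g=-\nabla h/h$ on $\{h>0\}$. We put $D_L=\infty$ if $h\notin W^{1,1}_{\rm loc}$, and $\Gamma=0$ if $P=P'=0$.

The ratio of the kinetic temperature to the critical temperature is
$$\tau(f)=\frac{E}{e_cM^{5/3}},\qquad e_c=\frac{3\,\zeta(5/2)}{2\pi\,\zeta(3/2)^{5/3}} .$$
When $\tau<1$, the equilibrium contains a Dirac mass. The question is whether solutions become singular in finite time.

### 1.2 Previous results

**Boltzmann–Nordheim.** For hard spheres, Escobedo and Velázquez [2, 3] proved finite-time blow-up and condensation whenever $\tau<1$; see also Lu [4]. Cai–Lu [5] and Luo–Liu [6] proved condensation for kernels that are more degenerate at small relative speed. All these results concern **homogeneous, radially symmetric** solutions.

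Without radial symmetry, Lu [7] obtained concentration as $t\to\infty$, and Li–Lu [8] obtained global solutions at high temperature. Briant and Einav [9] built a local theory for $W=|u|^\gamma b(\cos\theta)$ with $0\le\gamma\le1$, in which a solution is either global or becomes unbounded. To my knowledge, finite-time blow-up has not been proved for anisotropic or spatially inhomogeneous data, for any kernel.

**Landau.** The bosonic Landau–Coulomb equation models the condensation of dark matter into Bose stars [10, 11]. Gualdani, Pavlović, Toyota and Wynter [1] derived $Q_L$ from $Q_B$. They also report the existence of smooth solutions near equilibrium, due to Gualdani, Pavlović and Wynter. I know of no blow-up theorem for this equation, even for radial data.

The classical homogeneous Landau–Coulomb equation does not blow up (Guillen–Silvestre [12]), and neither does the inhomogeneous fermionic one (Golding–Henderson [13]). Singularities of the classical inhomogeneous equation are known for very hard potentials, $\gamma\in(\sqrt3,2]$ [14]. Blow-up is also known for Fokker–Planck models with a fixed heat bath [15–17].

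### 1.3 New results

For $Q_B$ we assume
$$W\ge w_0\langle u\rangle^{-3}\quad\text{for some }w_0>0. \tag{2}$$
This covers $|u|^\gamma b(\cos\theta)$ with $-3\le\gamma\le0$ and $\inf b>0$, with or without angular cut-off.

**Theorem 1 (dissipation gap).** *For each $\tau\in(0,1)$ there are $a_L(\tau),a_B(\tau)>0$ such that every $f\ge0$ on $\mathbb R^3$ with $0<M<\infty$ and $\tau(f)\le\tau$ satisfies*
$$D_L(f)\ge a_L(\tau)\,M,\qquad D_B(f)\ge a_B(\tau)\,w_0\,\frac{M^2}{1+M}.$$
*For $\tau\le\frac12$ one can take $a_L(\tau)=c\,\tau^{-3/2}$, with $c>0$ absolute.*

The constants involve no entropy bound, higher moment or regularity. This allows us to apply the inequality at each point $x$.

Call a solution $f\ge0$ of (1) *admissible* on $[0,T)$ if, for a.e. $t<T$, $f(t)$ is an integrable function and
$$M(f(t))=M(f_0),\quad E(f(t))\le E(f_0),\quad S(f(t))\ge S(f_0)+\int_0^t\!\!\int_{\mathbb T^3}D(f)\,dx\,dt'. \tag{3}$$
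Only (3) is used below, so the sense in which (1) holds does not matter.

**Theorem 2 (bounded lifespan).** *Let $f$ be admissible on $[0,T)$, with mass $M>0$ and $\tau=\tau(f_0)<1$.*

- *For $Q_L$, we have $T\le T_L(\tau)<\infty$. Moreover $T_L(\tau)\le C\tau^{21/10}$ for $\tau\le\frac14$.*
- *For $Q_B$ under (2), we have $T\le T_B(\tau)(1+M^{-1})/w_0<\infty$.*

*The functions $T_L$ and $T_B$ depend only on $\tau$.*

**Theorem 3 (blow-up).** *Let $0\le f_0\not\equiv0$, with $\langle v\rangle^kf_0\in L^\infty$ for all $k$ and $\tau(f_0)<1$.*

*(a) Let $f_0=f_0(v)$. The equation $\partial_tf=Q_L(f)$ has a unique maximal bounded solution, in the sense of §6.1. Its lifespan satisfies $T^*\le T_L(\tau(f_0))$, and*
$$1+\|f(t)\|_\infty\ge\big(16\pi(T^*-t)\big)^{-1/2}\qquad(0\le t<T^*).$$

*(b) Let $f_0=f_0(x,v)$ and $W=|u|^\gamma b(\cos\theta)$, with $-3<\gamma\le0$, $\inf b>0$ and $\int b\,d\sigma<\infty$. Equation (1) with $Q=Q_B$ has a unique maximal mild solution with $\langle v\rangle^7f$ bounded locally in time. Its lifespan $T^*$ is finite, and*
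$$\limsup_{t\uparrow T^*}\ \operatorname*{ess\,sup}_x\big(\|f\|_{L^1_v}+\|f\|_{L^\infty_v}\big)=\infty .$$
*For homogeneous data, $\limsup_{t\uparrow T^*}\|f(t)\|_\infty=\infty$.*

The threshold cannot be raised, because there is a smooth stationary solution for every $\tau>1$.

These theorems do not cover hard potentials, including hard spheres. I do not construct a measure-valued continuation past $T^*$. For the inhomogeneous Landau equation, the result is non-existence of global admissible solutions; I do not develop its local theory.

### 1.4 The idea

The derivation in [1] keeps the quantum parameter of order one in the weak-coupling limit and Taylor-expands $f$ itself along a collision. This exhibits $Q_L$ as an infinitesimal version of $Q_B$ with the Bose factors intact.

In the opposite direction, integrating the Landau gradient over collision spheres recovers finite collisions, again with the Bose factors intact (§2). These factors make it expensive for $g$ to fail to be a collision invariant where $f$ is large.

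If $g$ is nearly invariant, the volume of $\{g\le\ell\}$ grows faster than linearly in $\ell$ (§3). Since $f\approx1/g$ there, mass cannot concentrate (§4). But relaxation below the critical temperature requires concentration, so the dissipation cannot be small.

Several tools are borrowed. The view of the Landau operator as a diffusion on collision spheres is used in [12]. The spreading step in §3 follows Carleman and Pulvirenti–Wennberg [18], and the covering argument in §4 is of Krylov–Safonov type. Section 5 uses Lions' compactness of the gain term, proved as in [19]. Dissipation was used to force singularities in Fokker–Planck models in [16, 17].

Throughout, $B_r=B(0,r)$, and $f$ denotes an everywhere finite Borel representative.

## 2. From the Landau dissipation to finite collisions

For a collision, put
$$\Sigma=g+g_*,\qquad N=\frac1{e^{\Sigma/2}-1}=\frac{\sqrt{hh_*}}{1-\sqrt{hh_*}},$$
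and define $\Sigma',N'$ in the same way from $v',v_*'$. Let $\Sigma_{\min}=\min(\Sigma,\Sigma')$. Call the collision *unbalanced* if
$$\max(\Sigma,\Sigma')>\tfrac98\,\Sigma_{\min}.$$
Finally, set
$$J(f)=\int|u|^{-3}(N-N')^2\,d\Lambda .$$

**Lemma 4.**

*(a) $D_L(f)\ge8J(f)$.*

*(b) $\Gamma\ge4(N-N')^2$.*

*(c) On unbalanced collisions with $\Sigma_{\min}\le1$,*
$$|N-N'|\ge\frac1{9\Sigma_{\min}},\qquad \Gamma\ge\frac{f(v)}{648\,\Sigma_{\min}} .$$

*Proof.* Since $(1-h)(1-h_*)\le(1-\sqrt{hh_*})^2$, we have
$$(1+f)(1+f_*)\ge(1+N)^2,\qquad FF_*\ge N^2(1+N)^2. \tag{4}$$

(a) Assume $D_L<\infty$. Write $v=p+r\omega/2$ and $v_*=p-r\omega/2$, with $\omega\in S^2$. Then $d\Lambda=4\pi r^2\,dp\,dr\,d\omega\,d\sigma$, and exchanging the two pairs of velocities means exchanging $\omega$ and $\sigma$. We have
$$\nabla_\omega\Sigma=\tfrac r2(I-\omega\otimes\omega)(\nabla g-\nabla g_*),\qquad \nabla_\omega N=-\tfrac12N(1+N)\nabla_\omega\Sigma .$$
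By (4),
$$D_L=2\iint FF_*\,r^{-3}|\nabla_\omega\Sigma|^2\,dv\,dv_*\ge8\iint r^{-3}|\nabla_\omega N|^2\,dv\,dv_* .$$
The Poincaré inequality on $S^2$ reads
$$\int|\nabla_\omega N|^2d\omega\ge\iint(N(\omega)-N(\sigma))^2\,d\omega\,d\sigma,$$
and this gives (a).

To justify the computation, note that $hh_*\in W^{1,1}(S^2)$ for a.e. $(p,r)$. Apply the argument to $N$ truncated to $[1/j,j]$, which is a Lipschitz function of $hh_*$, and use Fatou's lemma.

(b) We have $\Gamma\ge4(\sqrt P-\sqrt{P'})^2$. By (4),
$$|\sqrt P-\sqrt{P'}|\ge(1+N)(1+N')\,\big|\sqrt{hh_*}-\sqrt{h'h_*'}\big|=|N-N'| .$$

(c) Let $n(y)=1/(e^{y/2}-1)$. The function $y\,n(y)$ decreases, and $n(y)\ge1/y$ on $(0,1]$. So $n(y)-n(9y/8)\ge n(y)/9\ge1/(9y)$ there. This proves the first bound.

For the second, label the four velocities so that $g_1+g_2=\Sigma_{\min}$. Put $\Delta=g_3+g_4-g_1-g_2$, which we may assume finite, and write $\bar y=\min(y,1)$. Then $\Delta\ge(g_3+g_4)/9$, so $\bar\Delta\ge\bar g_i/9$ for every $i$. Also $f_i\ge1/(2\bar g_i)$ for $i=1,2$, and $1+f_i\ge1/\bar g_i$ for all $i$. Hence, for any $i\ne j$,
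$$\Gamma=f_1f_2(1+f_3)(1+f_4)\,\Delta(1-e^{-\Delta})\ge\frac{\bar\Delta^2}{8\,\bar g_1\bar g_2\bar g_3\bar g_4}\ge\frac1{648\,\bar g_i\bar g_j}.$$
Take $i$ to be the label of $v$ and $j\in\{1,2\}\setminus\{i\}$. Then $1/\bar g_i\ge f(v)$ and $\bar g_j\le\Sigma_{\min}$. ∎

## 3. A spreading lemma

Put $z^\pm=\frac12(z\pm|z|\sigma)$. The collision of $v$ with $v+z$ produces $v+z^+$ and $v+z^-$. We need three geometric facts.

**(G1)** The ratio $s=|z^+|^2/|z|^2=\frac12(1+\hat z\cdot\sigma)$ is uniform on $[0,1]$, and $|z^-|^2=(1-s)|z|^2$. By rotation invariance and polar coordinates,
$$\iint\psi(s)\,\varphi(z^+)\,d\sigma\,dz=\int_0^1\psi(s)s^{-3/2}\,ds\int\varphi\qquad(\psi,\varphi\ge0).$$
The same holds for $z^-$, with weight $(1-s)^{-3/2}$.

**(G2)** The point $z^+$ is uniform on the sphere with diameter $[0,z]$. By the coarea formula, its law is $(\pi|z|)^{-1}\delta(|y|^2-y\cdot z)\,dy$.

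**(G3)** Let $Z_{j+1}=Z_j^+$, using independent uniform directions $\sigma_j$. If $Z_0=z\neq0$, the law of $Z_3$ dominates $(24\pi|z|^3)^{-1}\mathbf 1_{B_{|z|/24}}\,dy$.

To prove (G3), condition on $Z_1=w$. For fixed $y$, the variable $y\cdot w^+$ is uniform on an interval of length $|y||w|$ centred at $y\cdot w/2$. The left endpoint of this interval is nonpositive. By (G2) and $|w^+|\le|w|$, the conditional law of $Z_3$ dominates
$$\frac{\mathbf 1\{|y|<X\}}{\pi|w|^2|y|}\,dy,\qquad X=\tfrac12(|w|+\hat y\cdot w).$$
Now $0\le X\le|z|$. Since $\mathbb E|Z_1|=\frac23|z|$ and $\mathbb EZ_1=z/2$, we have $\mathbb EX\ge|z|/12$. Therefore $\mathbb P(X\ge|z|/24)\ge1/24$. Together with $|w|\le|z|$, this gives (G3).

Fix $\Theta=4\cdot15^3$.

**Lemma 5.** *There are absolute constants $\kappa\ge6$ and $\eta\in(0,1)$ with the following property. Let $\ell,\rho>0$ and $g(v)\le\ell$. Let $A\subset B(v,\rho)\cap\{g\le\ell\}$ have positive measure. Define*
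$$U(v,\ell,\rho)=\big\{(z,\sigma)\in B_\rho\times S^2:\ (v,v+z,\sigma)\text{ is unbalanced and }\Sigma_{\min}\le\kappa\ell\big\}.$$
*If $|U(v,\ell,\rho)|\le\eta|A|$, then*
$$|B(v,\rho)\cap\{g\le\kappa\ell\}|\ge\min\big\{\Theta\kappa|A|,\ \tfrac12|B_\rho|\big\}.$$

*Proof.* Translate so that $v=0$, and write $G=g/\ell$ and $U=U(v,\ell,\rho)$. Because $(4/3)^3>9/4$, we can fix an integer $k\geq1$ with
$$\frac{(4/3)^{3k}}{4\cdot24^3}\ge6\,\Theta\,(9/4)^k. \tag{5}$$
Put $\ell_j=6(9/4)^j$ and $\kappa=\ell_k$. The constant $\eta$ is chosen at the end.

*Step 1: $G\le6$ on most of a ball.* Define $r$ by $|B_r|=|A|/2$. Start the chain of (G3) from $Z_0$ uniform on $A\setminus B_r$. The density of $Z_0$ is at most $2/|A|$, and the chain stays in $B_\rho$.

Let $s_j=|Z_{j+1}|^2/|Z_j|^2$ and $\varepsilon=\sqrt\eta$. By (G1), the law of $Z_j$ restricted to the event $\{s_0,\dots,s_{j-1}\ge\varepsilon\}$ has density at most $(2\varepsilon^{-1/2})^j\cdot2/|A|$. Thus
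$$\mathbb P\big((Z_j,\sigma_j)\in U\text{ for some }j\le2\big)\le2\varepsilon+14\eta/\varepsilon=16\sqrt\eta .$$
Outside this event, we obtain successively $G(Z_{j+1})\le\frac98(1+G(Z_j))$ for $j=0,1,2$. Since $G(Z_0)\le1$, this gives $G(Z_3)\le6$.

Hence some $z_0\in A\setminus B_r$ satisfies $\mathbb P(G(Z_3)>6\mid Z_0=z_0)\le16\sqrt\eta$. Put $r_0=|z_0|/24$, so that $r/24\le r_0<\rho$. By (G3) and the hypothesis on $U$,
$$|B_{r_0}\cap\{G>6\}|\le C\sqrt\eta\,|B_{r_0}|,\qquad |U|\le C\eta\,|B_{r_0}|, \tag{6}$$
with $C$ absolute.

*Step 2: the ball grows.* Set $r_{j+1}=\min(\frac43r_j,\rho)$ and $q_j=|B_{r_j}\cap\{G>\ell_j\}|$.

Let $j<k$, and suppose that $z\in B_{r_{j+1}}$, $G(z)>\ell_{j+1}$ and $s\in[\frac7{16},\frac9{16}]$. Then $z^\pm\in B_{r_j}$. If both $G(z^\pm)\le\ell_j$, the outgoing sum is at most $2\ell_j\le\kappa$, while the incoming sum exceeds $\frac94\ell_j$. In that case $(z,\sigma)\in U$. By (G1),
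$$\tfrac18\,q_{j+1}\le|U|+2\cdot\tfrac18\,(16/7)^{3/2}q_j,\qquad\text{so}\qquad q_{j+1}\le8|U|+7q_j .$$

With (6), this gives $q_k\le C_k\sqrt\eta\,|B_{r_0}|$. Choose $\eta$ so that $C_k\sqrt\eta\le\frac12$. Then
$$|B_\rho\cap\{G\le\kappa\}|\ge\tfrac12|B_{r_k}|=\tfrac12\min\big\{(4/3)^{3k}|B_{r_0}|,\ |B_\rho|\big\}.$$
Since $|B_{r_0}|\ge|A|/(2\cdot24^3)$, the lemma follows from (5). ∎

## 4. Dissipation prevents concentration

Let $0\le f\in L^1(\mathbb R^3)$. Put $\Omega_\ell=\{g\le\ell\}$ and $V(\ell)=|\Omega_\ell|<\infty$, and define
$$m(\ell)=\int_0^\ell V(\lambda)\frac{d\lambda}{\lambda^2}=\int\Big(\frac1g-\frac1\ell\Big)_+dv .$$
Since $f\le1/g\le1+f$,
$$\int(f-1/\ell)_+\le m(\ell)\le\int_{\Omega_\ell}f\qquad(0<\ell\le1). \tag{7}$$

**Proposition 6.** *Let $0<\ell\le1/\kappa$. Then*
$$m(\ell)\le\tfrac14m(\kappa\ell)+C\ell\,J(f). \tag{8}$$
*If $W\ge\langle u\rangle^{-3}$, then for every $R>0$,*
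$$m(\ell)\le\tfrac12m(\kappa\ell)+E/R^2+C_R\sqrt{D_B(f)} . \tag{9}$$
*Here $C$ is absolute and $C_R$ depends only on $R$.*

*Proof of (8).* Put $\varepsilon=1/(\Theta\kappa)$. For each density point $y$ of $\Omega_\ell$, let $r(y)$ be the largest radius with $|\Omega_\ell\cap B(y,r)|=\varepsilon|B_r|$. These radii exist and are uniformly bounded. At larger radii the density is below $\varepsilon$.

The Vitali covering lemma gives disjoint balls $B(y_i,3r_i)$, with $r_i=r(y_i)$, such that the balls $B(y_i,15r_i)$ cover almost all of $\Omega_\ell$. With $A_i=\Omega_\ell\cap B(y_i,r_i)$, we get
$$V(\ell)\le15^3\sum_i|A_i| .$$

For $v\in A_i$, apply Lemma 5 with $A=A_i$ and $\rho=2r_i$. Note that $\Theta\kappa|A_i|=|B_{r_i}|\le\frac12|B_\rho|$. There are two cases.

- Some $v\in A_i$ has $|U(v,\ell,2r_i)|\le\eta|A_i|$. Then $|\Omega_{\kappa\ell}\cap B(y_i,3r_i)|\ge\Theta\kappa|A_i|$.
- No such $v$ exists. By Lemma 4(c), the part of $J$ with $v\in A_i$ is then at least
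$$(2r_i)^{-3}(9\kappa\ell)^{-2}\,\eta\,|A_i|^2=c\,\ell^{-2}|A_i|.$$

Summing over $i$ and using disjointness,
$$V(\ell)\le\frac{V(\kappa\ell)}{4\kappa}+C\ell^2J(f).$$
This holds at every level $\lambda\le\ell$. Integrating against $\lambda^{-2}d\lambda$ gives (8).

*Proof of (9).* Define $V_R$ and $m_R$ as above, with $\Omega_\lambda\cap B_R$ in place of $\Omega_\lambda$. As in (7), $m(\ell)\le m_R(\ell)+E/R^2$. We may therefore assume $m_R(\ell)>0$.

Choose $\rho=\rho(R)\ge2R$ with $\frac12|B_\rho|\ge\Theta\kappa|B_R|$. For $v\in\Omega_\lambda\cap B_R$, Lemma 5 with $A=\Omega_\lambda\cap B_R$ gives
$$V_R(\lambda)\le\frac{V(\kappa\lambda)}{4\kappa}+\eta^{-1}|U(v,\lambda,\rho)| .$$

Choose $\ell_*<\ell$ with $m_R(\ell_*)=\frac12m_R(\ell)$. For $v\in\Omega_{\ell_*}\cap B_R$, integrate over $\lambda\in(\ell_*,\ell)$ to get
$$\tfrac12m_R(\ell)-\tfrac14m(\kappa\ell)\le\eta^{-1}\int_0^\ell|U(v,\lambda,\rho)|\frac{d\lambda}{\lambda^2}. \tag{10}$$

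A collision contributes to the right side only if it is unbalanced, $|u|<\rho$ and $\Sigma_{\min}\le1$. Its contribution to the $\lambda$-integral is at most $\kappa/\Sigma_{\min}$.

Multiply (10) by $f(v)$ and integrate over $\Omega_{\ell_*}\cap B_R$. This set carries mass at least $\frac12m_R(\ell)$. By Lemma 4(c),
$$m_R(\ell)\,\big(m_R(\ell)-\tfrac12m(\kappa\ell)\big)_+\le C\int_{|u|<\rho}\Gamma\,d\Lambda\le C_RD_B(f).$$
This implies (9). ∎

## 5. Proofs of Theorems 1 and 2

### 5.1 Equilibria

We use the following classical fact (see [20]). Suppose $0\le h\not\equiv0$, $\int\langle v\rangle^2h<\infty$, and $hh_*=h'h_*'$ a.e. Then $h=e^{-\mu-\beta|v-w|^2}$ for some $\mu\in\mathbb R$, $\beta>0$ and $w\in\mathbb R^3$.

If also $h\le1$, then $\mu\ge0$. In that case $f=h/(1-h)$ satisfies
$$\tau(f)\ge1. \tag{11}$$
To see this, let $L_p=\sum_{n\ge1}n^{-p}e^{-n\mu}$. Summing the geometric series gives
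$$M=(\pi/\beta)^{3/2}L_{3/2},\qquad E\ge\frac3{2\beta}(\pi/\beta)^{3/2}L_{5/2},$$
with equality when $w=0$.

We have $\partial_\mu L_p=-L_{p-1}$, and $L_{3/2}^2\le L_{1/2}L_{5/2}$ by Cauchy–Schwarz. Hence $L_{5/2}/L_{3/2}^{5/3}$ increases with $\mu$, and its value at $\mu=0$ gives (11). The ratio tends to infinity with $\mu$, so smooth equilibria realise every $\tau>1$.

### 5.2 Proof of Theorem 1

By Lemma 4(a), it suffices to prove the first inequality for $J$.

Write $f(v)=\tilde f(M^{-1/3}v)$. Then $\tilde f$ has mass one, $\tau(\tilde f)=\tau(f)$ and $J(f)=MJ(\tilde f)$. Moreover,
$$D_B(f)\ge w_0\min(M,M^2)\,\tilde D_B(\tilde f),$$
where $\tilde D_B$ has kernel $\langle u\rangle^{-3}$. We may therefore assume $M=1$ and $W=\langle u\rangle^{-3}$.

Suppose the claim fails. Then there are $f_n$ of mass one, with $E(f_n)\le\tau e_c$, such that $J(f_n)\to0$ or $D_B(f_n)\to0$.

*Step 1: no concentration.* Let $\bar m(\ell)=\limsup_nm_n(\ell)$. Use (8), or use (9) and then let $R\to\infty$. In either case $\bar m(\ell)\le\frac12\bar m(\kappa\ell)$ for $\ell\le1/\kappa$. Since $\bar m(1)\le1$, (7) gives
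$$\limsup_n\int(f_n-\kappa^j)_+\le2^{-j}\qquad(j\ge1). \tag{12}$$
As $h_n\ge\min(f_n,\kappa)/(1+\kappa)$, it follows that $\liminf_n\int h_n>0$.

*Step 2: approximate equilibrium.* In both cases $\int\langle u\rangle^{-3}(N_n-N_n')^2d\Lambda\to0$; for $D_B$ this is Lemma 4(b). Also $|hh_*-h'h_*'|\le2|N-N'|$.

The region $|v|^2+|v_*|^2>R^2$ is invariant under collisions. By the energy bound, it contributes $O(R^{-2})$ to the integral of either product. Hence
$$\int|h_nh_{n*}-h_n'h_{n*}'|\,d\Lambda\to0. \tag{13}$$

*Step 3: compactness.* Let $Q^+(h)=\iint h'h_*'\,d\sigma\,dv_*$. Bobylev's identity (see [20]) states that
$$\widehat{Q^+(h)}(\xi)=\int\hat h(\xi^+)\hat h(\xi^-)\,d\sigma.$$
By Cauchy–Schwarz and (G2),
$$\int|\xi|\,|\widehat{Q^+(h)}|^2d\xi\le\frac1\pi\int\frac{|\hat h(y)|^2}{|y|}\Big(\int_{y^\perp}|\hat h|^2\Big)dy\le C\|\hat h\|_{H^1}^4 .$$
The last step uses the trace theorem and Hardy's inequality.

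Since $h_n^2\le f_n$, the norms $\|\hat h_n\|_{H^1}$ are bounded. So $Q^+(h_n)$ is bounded in $L^1\cap\dot H^{1/2}$, and hence relatively compact in $L^1_{\rm loc}$.

By (13), $Q^+(h_n)-h_n\int h_n\to0$ in $L^1$. Using Step 1 and the energy bound, we extract a subsequence with $h_n\to h\not\equiv0$ in $L^1$ and a.e.

*Step 4: contradiction.* By (13), $hh_*=h'h_*'$ a.e. So $f_n$ converges a.e. to an equilibrium $f_\infty=h/(1-h)$ as in §5.1. By (12) and the energy bound, $M(f_\infty)=1$. By Fatou's lemma, $E(f_\infty)\le\tau e_c$. This contradicts (11).

*Small $\tau$.* Keep $M=1$, and take $R^2=4\tau e_c$ and $\ell=4|B_R|=C\tau^{3/2}$. Then
$$\int\min(f,1/\ell)\le|B_R|/\ell+E/R^2\le\tfrac12 .$$
If $\tau$ is small enough that $\kappa\ell\le1$, then (7) gives $m(\ell)\ge\frac12$ and $m(\kappa\ell)\le1$. So (8) yields $J(f)\ge c\tau^{-3/2}$. The remaining $\tau\le\frac12$ are covered by the gap at $\tau=\frac12$, after decreasing $c$. ∎

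### 5.3 Proof of Theorem 2

Let $E=E(f_0)$, and fix $\tau'\in(\tau,1)$. At a time where (3) holds, let $M_x$ and $E_x$ be the mass and energy of $f(t,x,\cdot)$. Define the cold region
$$\mathcal C=\{x:\ E_x\le\tau'e_cM_x^{5/3}\}.$$
By Jensen's inequality,
$$\int_{\mathbb T^3\setminus\mathcal C}M_x\,dx\le\int_{\mathbb T^3}\Big(\frac{E_x}{\tau'e_c}\Big)^{3/5}dx\le(\tau/\tau')^{3/5}M .$$
So $\mathcal C$ carries mass at least $\alpha M$, where $\alpha=1-(\tau/\tau')^{3/5}>0$.

Apply Theorem 1 at each $x\in\mathcal C$. For $D_B$, use also the convexity of $y^2/(1+y)$. We obtain
$$\int D_L\,dx\ge a_L(\tau')\,\alpha M,\qquad\int D_B\,dx\ge a_B(\tau')\,w_0\,\frac{\alpha^2M^2}{1+M}. \tag{14}$$

For every $\beta>0$,
$$0\le\Phi(f)\le\beta|v|^2f-\log(1-e^{-\beta|v|^2}).$$
Integrating and optimising in $\beta$ gives $0\le S\le CE^{3/5}=C'\tau^{3/5}M$.

By (3) and (14), we conclude in the two cases that
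$$T\le\frac{C'\tau^{3/5}}{\alpha\,a_L(\tau')},\qquad T\le\frac{C'\tau^{3/5}}{\alpha^2a_B(\tau')}\cdot\frac{1+M^{-1}}{w_0}.$$
For $\tau\le\frac14$, the choice $\tau'=2\tau$ gives $T_L(\tau)\le C\tau^{3/5+3/2}=C\tau^{21/10}$. ∎

## 6. Proof of Theorem 3

It remains to construct local solutions, show that they are admissible, and show that they continue while bounded.

### 6.1 The Landau equation

Put
$$\mathsf A[\varphi]=K*\varphi,\qquad \mathsf b[\varphi]=K*\nabla\varphi=(-2u|u|^{-3})*\varphi.$$
Then $\operatorname{div}\mathsf b[\varphi]=-8\pi\varphi$, and the equation is
$$\partial_tf=\operatorname{div}\big(\mathsf A[F]\nabla f-F\,\mathsf b[f]\big).$$

A *bounded solution* on $[0,T)$ is a nonnegative distributional solution $f\in C([0,T);L^2)$ such that
$$\langle v\rangle^kf\in L^\infty,\qquad \langle v\rangle^k\nabla f\in L^2\qquad\text{on }(0,T')\times\mathbb R^3$$
for all $k$ and all $T'<T$. This class contains all smooth, rapidly decaying solutions.

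The Hölder and Hardy–Littlewood–Sobolev inequalities give
$$\|\mathsf A[\varphi]\|_\infty+\|\mathsf b[\varphi]\|_{L^6}\le C\|\varphi\|_{L^1\cap L^2},\qquad\|\mathsf b[\varphi]\|_\infty\le C\|\varphi\|_{L^1\cap L^\infty}. \tag{15}$$
For $\varphi\ge0$ of mass $M>0$ we also have the standard bound
$$\mathsf A[\varphi]\ge c\langle v\rangle^{-3}I, \tag{16}$$
where $c$ depends only on $M$ and on upper bounds for $E(\varphi)$ and $\|\varphi\|_\infty$.

Indeed, $e\cdot K(u)e=\operatorname{dist}(v_*,v+\mathbb Re)^2/|u|^3$ for unit vectors $e$. A fixed ball holds half of the mass, and its intersection with a sufficiently thin tube around any line holds at most a quarter.

**Existence.** Let $y$ solve $y'=8\pi y^3$ with $y(0)=1+\|f_0\|_\infty$. It exists up to $T_1=1/(16\pi y(0)^2)$.

Let $\chi_\nu$ be a standard mollifier, $0<\nu\le1$. Put $f^\nu(t)=\chi_\nu*f_0$ for $t\le0$. Set $\tilde f(t)=\chi_\nu*f^\nu(t-\nu)$ and $\tilde F=\tilde f(1+\tilde f)$. On successive intervals of length $\nu$, let $f=f^\nu$ solve
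$$\partial_tf=\operatorname{div}\big((\nu I+\mathsf A[\tilde F])\nabla f-F\,\mathsf b[\tilde f]\big).$$
On each interval this is a uniformly parabolic semilinear equation with given bounded coefficients, smooth in $v$. It has a classical solution for as long as that solution stays bounded [21, Ch. V].

In non-divergence form the equation reads
$$\partial_tf=(\nu I+\mathsf A[\tilde F]):\nabla^2f+\big(\mathsf b[\tilde F]-(1+2f)\mathsf b[\tilde f]\big)\cdot\nabla f+8\pi\tilde f\,f(1+f).$$
The maximum principle and induction over the intervals give $0\le f^\nu\le y(t)-1$ for $t<T_1$.

Comparison with $C_ke^{C_kt}\langle v\rangle^{-k}$ gives rapid decay, and hence conservation of mass. By (15), the coefficients are then bounded uniformly in $\nu$ on $[0,T']$, for each $T'<T_1$. So the constants $C_k$ can be taken independent of $\nu$. In particular, (16) holds uniformly for $\mathsf A[\tilde F]\ge\mathsf A[\tilde f]$.

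Test the equation with $\langle v\rangle^{2k+3}f^\nu$. By (16), rapid decay and Young's inequality, $\langle v\rangle^k\nabla f^\nu$ is bounded in $L^2_{t,v}$. Thus $\partial_tf^\nu$ is bounded in $L^2_tH^{-1}_v$.

By the Aubin–Lions lemma and uniform decay, a subsequence converges in $L^p_{t,v}$ for every $1\le p<\infty$, and $\tilde f$ has the same limit. By (15), the coefficients converge strongly. The limit is a bounded solution on $[0,T_1)$.

**Admissibility.** For any bounded solution, the decay assumptions allow testing with $1$ and $|v|^2$. This gives conservation of mass. It also gives conservation of energy, by symmetrisation and $K(u)u=0$.

For $0<\varepsilon<1$, let $\Phi_\varepsilon(f)=\int_0^f\log\frac{1+r}{\varepsilon+r}\,dr$. The chain rule and conservation of mass give
$$\frac d{dt}\int\Phi_\varepsilon(f)=\int\frac{1-\varepsilon}{(1+f)(\varepsilon+f)}\,\nabla f\cdot\big(\mathsf A[F]\nabla f-F\,\mathsf b[f]\big).$$
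Integrate in time and let $\varepsilon\downarrow0$. Use monotone convergence for $\Phi_\varepsilon$ and the $\mathsf A$ term, and dominated convergence for the $\mathsf b$ term.

Since $\nabla f=0$ a.e. on $\{f=0\}$, the limiting rate is
$$\int_{\{f>0\}}\frac{\nabla f\cdot\mathsf A[F]\nabla f}{F}-\iint\nabla f\cdot K(u)\nabla f_*=D_L(f).$$
So (3) holds with equality.

**Uniqueness.** Let $d=f_1-f_2$ be the difference of two bounded solutions with the same datum. The difference of their fluxes is $\mathsf A[F_1]\nabla d-d\,\mathsf b[f_1]+\mathcal R$, where
$$\mathcal R=\mathsf A[F_1-F_2]\nabla f_2-d\,(f_1+f_2)\,\mathsf b[f_1]-F_2\,\mathsf b[d].$$
Put $X=\int\langle v\rangle^4d^2$. By (15) and rapid decay,
$$\int\langle v\rangle^7|\mathcal R|^2\le\phi(t)X,\qquad \phi=C\big(1+\|\langle v\rangle^4\nabla f_2\|_{L^2}^2\big)\in L^1_{\rm loc}.$$

Test the equation for $d$ with $\langle v\rangle^4d$. After integration by parts, the term $d\,\mathsf b[f_1]$ contributes at most $CX$, because $\mathsf b[f_1]$ and its divergence are bounded. The other terms containing $\nabla d$ are absorbed by the diffusion, using (16) and Young's inequality. Hence $X'\le C\phi X$, and $d=0$.

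**Conclusion.** Theorem 2 gives $T^*\le T_L(\tau(f_0))$. Restarting the construction at time $t$ gives
$$T^*-t\ge\frac1{16\pi(1+\|f(t)\|_\infty)^2}.$$
This proves (a). ∎

### 6.2 The Boltzmann equation

Write $\|\varphi\|=\|\langle v\rangle^7\varphi\|_\infty$ and $[\varphi]=\|\varphi\|_{L^1_v}+\|\varphi\|_{L^\infty_v}$, so that $[\varphi]\le C\|\varphi\|$. We have
$$P'-P=f'f_*'(1+f+f_*)-ff_*(1+f'+f_*').$$
This is even in $\sigma$. For upper bounds we may therefore fold $b$ onto the range $s=\sin^2(\theta/2)\le\frac12$.

Since $|v-v'|=\sqrt s\,|v'-v_*'|$, we have $|v|\le2|v'|+\sqrt s\,|v_*'|$. Thus
$$\langle v\rangle^7\le C\big(\langle v'\rangle^7+s^{7/2}\langle v_*'\rangle^7\big).$$

Apply (G1) with $z=v_*-v$. The resulting angular weights, $(1-s)^{-(3+\gamma)/2}$ and $s^{(4-\gamma)/2}$, are bounded for $s\le\frac12$. Also $|\cdot|^\gamma*|\varphi|\le C[\varphi]$. Hence
$$\Big\|\iint W\varphi'\psi_*'\,d\sigma\,dv_*\Big\|\le C\big(\|\varphi\|\,[\psi]+\|\psi\|\,[\varphi]\big).$$
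The loss term is $f$ times a function bounded by $C(1+[f])^2$.

Now take essential suprema in $x$ in both norms. It follows that $Q_B$ is Lipschitz on $\|\cdot\|$-bounded sets, and that
$$\|Q_B(f)\|\le C(1+[f])^2\|f\|. \tag{17}$$
On a bounded set of nonnegative functions, $Q_B(f)+\lambda f\ge0$ for large $\lambda$. Picard iteration along characteristics therefore gives a unique nonnegative maximal mild solution. By (17) and Gronwall's lemma, it continues as long as $[f]$ stays bounded.

Mass and energy are conserved, since the corresponding collision integrals converge absolutely.

For the entropy, let $\Phi_j(f)=\int_0^f\min(\Phi',j)$ and $g_j=\min(g,j)$. The chain rule along characteristics and symmetrisation give
$$\frac d{dt}\iint\Phi_j(f)\,dv\,dx=\frac14\iint W\,(P-P')\,(g_j'+g_{j*}'-g_j-g_{j*})\,d\Lambda\,dx .$$
As $j\to\infty$, the integrand tends to $W\Gamma$. It is bounded below by
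$$-W\big(P(g+g_*)+P'(g'+g_*')\big),$$
with the convention $0\cdot\infty=0$. This lower bound is integrable, because $fg\le\sqrt f\le C\langle v\rangle^{-7/2}$.

Fatou's lemma now gives (3). Theorem 2 gives $T^*<\infty$, so $[f]$ is unbounded as $t\uparrow T^*$. For homogeneous data the $L^1_v$ norm is constant, so the $L^\infty$ norm is unbounded. This proves (b). ∎

## 7. Two complements

**The lifespan bound is uniform in the grazing limit.** Let $W=|u|^{-3}b(\cos\theta)$ with any $b\ge0$. The Legendre polynomials satisfy
$$1-\mathrm P_n(\cos\theta)\ge\tfrac12\sin^2\theta\qquad(n\ge1).$$
This is immediate for $n=1$, and follows from Laplace's integral formula for $n\ge2$.

Use Lemma 4(b) and expand in spherical harmonics, first truncating $b$ and $N$. This gives
$$D_B(f)\ge\tfrac12\Big(\int b\sin^2\theta\,d\sigma\Big)J(f).$$
Section 5.2 proved the gap for $J$. So for these kernels, the lifespan bound depends only on $\tau$ and on a positive lower bound for $\int b\sin^2\theta\,d\sigma$. This integral stays fixed when $Q_B$ tends to $Q_L$ at fixed quantum parameter.

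**Dense data.** Let $f_0=\lambda\varphi(v)$, with $0\le\varphi\not\equiv0$ fixed, bounded and rapidly decaying. Then $\tau(f_0)$ is proportional to $\lambda^{-2/3}$. For large $\lambda$, Theorems 2 and 3(a) bound the Landau blow-up time on both sides:
$$c_\varphi\,\lambda^{-2}\le T^*\le C_\varphi\,\lambda^{-7/5}.$$

## References

1. M. P. Gualdani, N. Pavlović, J. Toyota, D. Wynter, *From the quantum Boltzmann operator to the quantum Landau operator*, arXiv:2511.19823.
2. M. Escobedo, J. J. L. Velázquez, *Finite time blow-up and condensation for the bosonic Nordheim equation*, Invent. Math. 200 (2015).
3. M. Escobedo, J. J. L. Velázquez, *On the blow up and condensation of supercritical solutions of the Nordheim equation for bosons*, Comm. Math. Phys. 330 (2014).
4. X. Lu, *The Boltzmann equation for Bose–Einstein particles: condensation in finite time*, J. Stat. Phys. 150 (2013).
5. S. Cai, X. Lu, *The spatially homogeneous Boltzmann equation for Bose–Einstein particles: rate of strong convergence to equilibrium*, arXiv:1808.04038.
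6. S. Luo, J.-G. Liu, *Bose–Einstein condensation without an initial low-energy concentration assumption*, arXiv:2609.01436.
7. X. Lu, *The Boltzmann equation for Bose–Einstein particles: velocity concentration and convergence to equilibrium*, J. Stat. Phys. 119 (2005).
8. W. Li, X. Lu, *Global existence of solutions of the Boltzmann equation for Bose–Einstein particles with anisotropic initial data*, arXiv:1706.06235.
9. M. Briant, A. Einav, *On the Cauchy problem for the homogeneous Boltzmann–Nordheim equation for bosons*, arXiv:1310.7220.
10. D. G. Levkov, A. G. Panin, I. I. Tkachev, *Gravitational Bose–Einstein condensation in the kinetic regime*, Phys. Rev. Lett. 121 (2018), 151301.
11. P.-H. Chavanis, *Landau equation for self-gravitating classical and quantum particles: application to dark matter*, Eur. Phys. J. Plus 136 (2021).
12. N. Guillen, L. Silvestre, *The Landau equation does not blow up*, Acta Math. 234 (2025).
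13. W. Golding, C. Henderson, *Global smooth solutions to the inhomogeneous Landau–Fermi–Dirac equation*, arXiv:2608.31071.
14. J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol, J. Yang, *Finite time singularities in the Landau equation with very hard potentials*, arXiv:2602.05981.
15. G. Toscani, *Finite time blow up in Kaniadakis–Quarati model of Bose–Einstein particles*, Comm. Partial Differential Equations 37 (2012).
16. J. A. Carrillo, K. Hopf, J. L. Rodrigo, *On the singularity formation and relaxation to equilibrium in 1D Fokker–Planck model with superlinear drift*, arXiv:1901.11098.
17. K. Hopf, *Singularities in $L^1$-supercritical Fokker–Planck equations: a qualitative analysis*, arXiv:2107.08531.
18. A. Pulvirenti, B. Wennberg, *A Maxwellian lower bound for solutions to the Boltzmann equation*, Comm. Math. Phys. 183 (1997).
19. F. Bouchut, L. Desvillettes, *A proof of the smoothing properties of the positive part of Boltzmann's kernel*, Rev. Mat. Iberoamericana 14 (1998).
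20. C. Villani, *A review of mathematical topics in collisional kinetic theory*, Handbook of Mathematical Fluid Dynamics I, North-Holland, 2002.
21. O. A. Ladyženskaja, V. A. Solonnikov, N. N. Ural'ceva, *Linear and Quasi-linear Equations of Parabolic Type*, AMS, 1968.
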